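\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title[Intervals of length close to $\sqrt{x}$]{On multiplicative functions and large prime factors\\ in intervals of length close to $\sqrt{x}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the factorization of the integers in every interval $(x,x+h]$ when $h$ lies between $\sqrt x$ and Cram\'er's length $\sqrt x\log x$. From the Riemann hypothesis we deduce that the M\"obius function cancels, and that smooth numbers have Dickman's density, as soon as $h\ge \sqrt x(\log x)^{0.1535}$. We also deduce that for large $x$ the interval $(x,x+C\sqrt x]$ contains an integer with a prime factor greater than $x^{1-2/C}$.
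\end{abstract}
\maketitle

\section{Introduction}

\subsection{Short intervals and the Riemann hypothesis}
Let $x$ be large and set $L=\log x$. We write $P^+(n)$ for the largest prime factor of $n$, and $\omega(n)$ and $\Omega(n)$ for the number of prime factors counted without and with multiplicity.

Cram\'er \cite{cramer} deduced from the Riemann hypothesis (RH) that $(x,x+h]$ contains a prime when $h$ is a large multiple of $\sqrt x L$. The zeros up to height $x/h$ contribute an error of order $\sqrt xL$ to the explicit formula, so for shorter intervals this error exceeds the main term. We ask how much of the multiplicative structure of the integers can still be determined below Cram\'er's length.

A proof of RH by Alp\"oge and Claude has recently been announced, see \cite{rh}. We use only its statement, which we keep as a hypothesis in our theorems. Granted that proof, all our results are unconditional.

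\subsection{The M\"obius function and the divisor functions}
Without RH, Matom\"aki and Ter\"av\"ainen \cite{mt} proved that
\begin{equation}\label{mobius}
\sum_{x<n\le x+h}\mu(n)=o(h)
\end{equation}
for $h\ge x^{0.55+\eps}$.On RH, Soundararajan's bound \cite{soundmobius} for the partial sums of $\mu$ gives \eqref{mobius} for $h\ge\sqrt x\exp(L^{1/2+\eps})$. Mean square estimates with logarithmic losses are due to Gao (see \cite{mr}) and to Chinis \cite{chinis}. Arguments of that kind lead to lengths $\sqrt xL^A$, and we do not know of an earlier result on RH alone with $A<1$. Even the exponent $1/4$ is a natural barrier for Perron's formula, since $1/|\zeta(s)|$ is expected to have mean size $L^{1/4}$ near the critical line.

For the divisor function $d_k(n)$, Perron's formula and Harper's moment bounds \cite{harper} on RH lead to the length $\sqrt xL^{(k/2-1)^2+\eps}$. For $k=4$, the range $h/(\sqrt xL)\to\infty$ was obtained without RH by Garaev, Luca and Nowak \cite{gln}.

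\subsection{Smooth numbers and large prime factors}
Let $\Psi(x,y)$ count the $n\le x$ with $P^+(n)\le y$, and let $\rho$ be Dickman's function. For fixed $u\ge1$, the formula
\begin{equation}\label{dickman}
\Psi(x+h,x^{1/u})-\Psi(x,x^{1/u})\sim\rho(u)h
\end{equation}
is known on RH for $h\ge x^{1/2+\eps}$, see \cite{younis} as well as \cite{fg}. The existence of $x^{1/u}$-smooth numbers in $(x,x+C(u)\sqrt x]$ was proved on RH by Soundararajan \cite{soundsmooth} and without RH by Matom\"aki and Radziwi{\l}{\l} \cite{mr}. Neither argument yields a positive proportion.

The opposite problem, that of finding an integer with a very large prime factor, goes back to Ramachandra \cite{ramachandra}. For $h=\sqrt x$, Baker and Harman \cite{bh} obtained $P^+(n)>x^{0.7428}$, and to our knowledge the exponent has remained below $3/4$ for all $h\ll\sqrt x$. Merikoski \cite{merikoski} sought a counterpart of the theorem on smooth numbers. He obtained the exponent $18/19$ for $h=\sqrt xL^{1.39}$ and left the intervals $(x,x+C\sqrt x]$ open.

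\subsection{Admissible lengths}
Set
\[
Q(\beta)=\beta\log\beta-\beta+1,\qquad \kappa_0=Q(\tfrac12)=\frac{1-\log 2}{2}=0.15342\ldots.
\]

\begin{theorem}\label{thmall}
Assume RH, and fix $\kappa>\kappa_0$ and $u\ge1$. Then \eqref{mobius} and \eqref{dickman} hold uniformly for $\sqrt xL^{\kappa}\le h\le x$. Moreover, for fixed $k\ge2$ and $\eps>0$ one has
\[
\sum_{x<n\le x+h}d_k(n)\sim\frac{hL^{k-1}}{(k-1)!}\qquad\text{for}\quad \sqrt xL^{Q(k/2)+\eps}\le h\le x.
\]
\end{theorem}

Note that $Q(\beta)<(\beta-1)^2$ for $\beta\ne1$. For $d_4$, for instance, the exponent $1$ is replaced by $\log4-1=0.386\ldots$. Between consecutive squares we can allow only very few exceptions.

\begin{theorem}\label{thmsquares}
Assume RH and let $\eps>0$. For all but $O_\eps((\log N)^{0.307})$ integers $m\in(N,2N]$ one has
\[
\bigg|\sum_{m^2<n\le (m+1)^2}\mu(n)\bigg|\le\eps m.
\]
\end{theorem}

The problem on intervals of length $C\sqrt x$ has the following answer, in which the exponent tends to $1$ with $C$.

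\begin{theorem}\label{thmprime}
Assume RH, and fix $C>0$ and $\eps>0$. For all large $x$ there is an integer $n\in(x,x+C\sqrt x]$ with
\[
P^+(n)>x^{\frac{C}{C+2}-\eps}.
\]
\end{theorem}

We do not obtain \eqref{mobius} for every interval of length $\sqrt x$. The obstruction is described in $\mathsection$5.

\subsection{Proof techniques}
We write each integer as an $x^\delta$-smooth part times a product of boundedly many large primes. On the critical line, the large primes contribute a factor which is controlled by the number of zeros within $O(1/L)$ of the point. We estimate that number by a short sum over primes, following Selberg \cite{selberg}.

The main point is the treatment of the smooth part. We replace its Dirichlet series by the \emph{square} of a short Dirichlet polynomial, supported on integers with half the typical number of prime factors. This changes the arithmetic sum only on a set which a sieve shows to be negligible. It lowers the mean absolute value on the critical line from $L^{1/4}$ to $L^{\kappa_0+o(1)}$.

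Restricting to a typical number of prime factors is a classical device. It was used for $d_k$ in almost all short intervals in \cite{mrt,sun}, where the function $Q$ also appears. Pairing the primes with the square of a Dirichlet polynomial is Soundararajan's idea \cite{soundsmooth}. Our proof of Theorem \ref{thmprime} follows his, with the sizes of the variables reversed.

\section{Results}

Fix $\alpha>0$, $A\ge1$ and a continuous function $F:(0,\infty)\to\C$ with $|F|\le\alpha$. A multiplicative function $f$, which may depend on $x$, is \emph{of type $\alpha$} if
\begin{enumerate}
\item[(a)] $|f(p)|\le\alpha$, and $|f(p^\nu)|\le(\nu+1)^A$ for $\nu\ge2$;
\item[(b)] for every $\delta>0$, one has $f(p)=F(\log p/L)+o(1)$ uniformly for $x^\delta<p\le x^{3/2}$.
\end{enumerate}
Set $\beta=\alpha/2$ and
\[
\cM=\frac1x\sum_{x<n\le2x}f(n),\qquad
h_\alpha=\sqrt x\,L^{Q(\beta)}\exp\big(|\log\beta|(\log L)^{2/3}\big).
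\]

\begin{theorem}\label{general}
Assume RH and let $f$ be of type $\alpha$. If $h\le x$ and $h/h_\alpha\to\infty$, then
\[
\sum_{x<n\le x+h}f(n)=h\cM+o(hL^{\alpha-1}).
\]
\end{theorem}

\begin{theorem}\label{exceptional}
Assume RH. Let $f$ be of type $1$ with $|f|\le1$, let $\eps>0$, and let $x^{9/20}\le h\le x^{3/5}$. Consider disjoint intervals $J\subset[x,2x]$, each of length $|J|\ge h$, such that
\[
\bigg|\sum_{n\in J}f(n)-|J|\cM\bigg|>\eps|J|.
\]
Then their total length is $O(xL^{1-\log2+\eps}/h)$, where the constant depends on $\eps$ and on the data in \textnormal{(b)}.
\end{theorem}

\begin{remark}
Nothing is assumed about $f(p)$ for $p\le x^{o(1)}$ apart from its size. Also $h_2=\sqrt x$. Hence for functions of type $2$, such as $\mu(n)d_2(n)$, the condition in Theorem \ref{general} is just $h/\sqrt x\to\infty$.
\end{remark}

The assertions of Theorem \ref{thmall} on $\mu$ and $d_k$ follow from Theorem \ref{general} and the classical mean values of these functions. For \eqref{dickman}, choose continuous functions $F_\pm$ with
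\[
1_{v\le 1/u-\eps}\le F_-(v)\le 1_{v\le1/u}\le F_+(v)\le 1_{v\le1/u+\eps}.
\]
The completely multiplicative functions with $f_\pm(p)=F_\pm(\log p/L)$ are of type $1$ and enclose the indicator of the $x^{1/u}$-smooth numbers. We apply Theorem \ref{general} and Dickman's theorem, and then let $\eps\to0$.

Theorem \ref{thmsquares} is the case $f=\mu$, $h=\sqrt x$ of Theorem \ref{exceptional}, applied in $O(1)$ dyadic ranges, since $1-\log2<0.307$.

\subsection{The smoothing argument}
Fix $0<\delta<1/100$ and then $0<\eta<1$. Set
\[
z=x^\delta,\qquad Y=x^{1/20},\qquad K=\lceil2/\delta\rceil,\qquad \cP=\prod_{1/\eta<p\le z}p.
\]
Let $\cD$ be the set of $d\mid\cP$ such that $d\le Y$ and
\begin{equation}\label{typical}
|\omega(d)-\beta\log L|\le(\log L)^{2/3}.
\end{equation}
The small primes are represented by
\[
B(s)=\sum_{a}\frac{b(a)}{a^s}=G(s)D(s)^2,\qquad
G(s)=\sum_{\substack{a_0\le Y\\ P^+(a_0)\le1/\eta}}\frac{f(a_0)}{a_0^s},\qquad
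D(s)=\sum_{d\in\cD}\frac{f(d)}{2^{\omega(d)}d^s},
\]
with the convention $P^+(1)=1$. Note that $b(a)=0$ for $a>Y^3$.

Choose $\widetilde F\in C_c^\infty((\delta,2))$ with $|\widetilde F|\le\alpha$, and with $|\widetilde F-F|\le\eta$ on $[(1+\eta)\delta,\frac32]$. The large primes are represented by
\[
R(s)=\sum_m\frac{r(m)}{m^s}=\sum_{j=1}^K\frac{P(s)^j}{j!},\qquad
P(s)=\sum_p\frac{\widetilde F(\log p/L)}{p^s}.
\]
Let $\widetilde f(n)$ be the coefficients of $B(s)R(s)$.

Fix $\psi\in C_c^\infty((0,1))$ with $0\le\psi\le1$ and $\psi=1$ on $[\delta,1-\delta]$. Throughout, we suppose that
\begin{equation}\label{range}
x\le y\le2x,\qquad x^{1/3}\le T\le x^{3/5},
\end{equation}
and we write $H=x/T$ and $I_y=(y,y+y/T]$. The smoothed sum is
\[
\cS(y)=\sum_n\widetilde f(n)\,\psi\big(T(n/y-1)\big).
\]
The Mellin transform $\Phi(s)=\int\psi(T(u-1))u^{s-1}du$ is entire. With $s=\sigma+it$, integration by parts gives
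\begin{equation}\label{Phi}
\Phi(s)\ll T^{-1}(1+|t|/T)^{-2}\qquad(\tfrac12\le\sigma\le1).
\end{equation}
Unless we say otherwise, implied constants and $o(1)$ terms may depend on all the fixed data. They are uniform in the range \eqref{range}.

\subsection{The main term and the error terms}
The proofs reduce to the following three lemmas. We assume RH in the last two.

\begin{lemma}\label{approx}
There is a constant $C_\delta$, depending only on $\alpha$, $A$ and $\delta$, such that
\[
\sum_{n\in I_y}f(n)-\cS(y)\ll(\delta+C_\delta\eta+o(1))HL^{\alpha-1}.
\]
The implied constant depends only on $\alpha$ and $A$.
\end{lemma}

\begin{lemma}\label{mainterm}
There is a number $\cM^*$, independent of $y$ and $T$, such that
\[
\cS(y)=\frac yT\cM^*+\cE(y)+O(HL^{\alpha-2}),
\]
where
\[
\cE(y)=\frac1{2\pi}\int_{|t|\ge z^{1/4}}(BR\Phi)(\tfrac12+it)\,y^{1/2+it}dt.
\]
\end{lemma}

\begin{lemma}\label{critical}
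We have $\cE(y)\ll h_\alpha L^{\alpha-1}$. If $\alpha=1$, then also
\[
\int_x^{2x}|\cE(y)|^2dy\ll xHL^{1-\log2+o(1)}.
\]
\end{lemma}

To deduce Theorem \ref{general}, put $h'=\min(h,x^{3/5})$, so that $h'/h_\alpha\to\infty$. An interval $J\subset(x,2x]$ of length at least $h'$ splits into intervals of lengths between $h'$ and $2h'$. Each of these has the form $I_y$, with $y$ and $T$ as in \eqref{range}. The three lemmas give
\begin{equation}\label{compare}
\frac1{|J|}\sum_{n\in J}f(n)=\cM^*+O_{\alpha,A}\big((\delta+C_\delta\eta+o(1))L^{\alpha-1}\big).
\end{equation}
We compare $J=(x,x+h]$ with $J=(x,2x]$. Letting $x\to\infty$, then $\eta\to0$, and then $\delta\to0$ proves Theorem \ref{general}.

For Theorem \ref{exceptional}, take $T=cx/h$ with $c$ large in terms of $\eps$, and put $m(y)=(T/y)\sum_{n\in I_y}f(n)$. Then $|m(y)|\le2$. Since $T\log(1+1/T)=1+O(1/T)$, we have
\[
\int_Jm(y)dy=\sum_{n\in J}f(n)+O(h/c+|J|/T),
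\]
with an absolute constant. Hence each interval $J$ in the theorem has a subset of measure $\gg\eps|J|$ on which $|m(y)-\cM|>\eps/2$.

Choose $\delta$ and $\eta$ small in terms of $\eps$. By Lemmas \ref{approx} and \ref{mainterm}, and by \eqref{compare} for $(x,2x]$, we have $|\cE(y)|\gg\eps H$ on these subsets. The second part of Lemma \ref{critical} bounds their total measure, and Theorem \ref{exceptional} follows.

\section{Preliminary tools}

Let $f^+$ be the multiplicative function with $f^+(p)=\alpha$ and $f^+(p^\nu)=(\nu+1)^A$ for $\nu\ge2$, so that $|f|\le f^+$. We need three standard estimates. The first is Shiu's theorem \cite{shiu}, which gives
\begin{equation}\label{shiu}
\sum_{u<n\le u+v}f^+(n)\ll_{\alpha,A}v(\log u)^{\alpha-1}\qquad(2\le u^{1/4}\le v\le u).
\end{equation}
The second is the sieve bound \cite[Chapter 3]{mv}
\begin{equation}\label{sieve}
\#\{u<n\le u+v:\ p\mid n\Rightarrow p>z\}\ll\frac v{\log z}\qquad(v\ge z\ge2).
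\end{equation}
The third is the mean value theorem
\begin{equation}\label{mvt}
\int_{-U}^U\Big|\sum_{n\le N}c_nn^{-it}\Big|^2dt\ll(U+N)\sum_{n\le N}|c_n|^2.
\end{equation}
The constants in \eqref{sieve} and \eqref{mvt} are absolute.

\begin{lemma}\label{squares}
Let $E\ge1$. An interval in $(x,3x]$ of length $v\ge x^{2/5}$ contains $O(v/E+vx^{-1/15})$ integers divisible by a square $e^2$ with $e>E$.
\end{lemma}

\begin{proof}
The $e\le x^{1/3}$ account for $O(v/E+x^{1/3})$ integers. Otherwise the integer is $ce^2$ with $c\le3x^{1/3}$. For each $c$ there are $O(1+v/\sqrt{cx})$ values of $e$, and these total $O(x^{1/3}+vx^{-1/3})$.
\end{proof}

From now on $\frac12+i\gamma$ runs over the non-trivial zeros of $\zeta(s)$, with multiplicity, and RH says that $\gamma\in\R$. Let $g$ be continuous, piecewise smooth and compactly supported, and put $\widehat g(\xi)=\int g(u)e^{i\xi u}du$. Weil's explicit formula \cite[Theorem 12.13]{mv} can be written as
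\begin{equation}\label{weil}
\sum_\gamma\widehat g(\gamma)=\widehat g(\tfrac i2)+\widehat g(-\tfrac i2)-\sum_n\frac{\Lambda(n)}{\sqrt n}\big(g(\log n)+g(-\log n)\big)+\frac1{2\pi}\int_\R\widehat g(\xi)\Theta(\xi)d\xi,
\end{equation}
where
\[
\Theta(\xi)=\operatorname{Re}\frac{\Gamma'}{\Gamma}\Big(\frac14+\frac{i\xi}2\Big)-\log\pi=\log(2+|\xi|)+O(1).
\]
If $g$ is supported in $[1,\infty)$, then \eqref{weil} takes the classical form
\begin{equation}\label{classical}
\sum_n\frac{\Lambda(n)}{\sqrt n}g(\log n)=\widehat g(-\tfrac i2)-\sum_\gamma\widehat g(\gamma)-\int_1^\infty\frac{g(u)e^{-5u/2}}{1-e^{-2u}}du.
\end{equation}

We set
\[
Z(t)=1+\sum_\gamma\frac1{1+L^2(t-\gamma)^2},\qquad W(v)=\frac{\widetilde F(v)}v,\qquad M(s)=\int W(v)x^{v(1-s)}dv.
\]
The standard count of zeros in unit intervals gives $Z(t)\ll\log(2+|t|)$. Repeated integration by parts gives
\begin{equation}\label{Msmall}
M(s)\ll z^{-1}\qquad(\tfrac12\le\sigma\le1,\ |t|\ge z^{1/4}).
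\end{equation}

\begin{lemma}\label{primes}
Assume RH. For $\frac12\le\sigma\le1$ we have
\[
P(s)-M(s)\ll z^{1/2-\sigma}\big(1+(\sigma-\tfrac12)L\big)^2Z(t).
\]
\end{lemma}

\begin{proof}
Apply \eqref{classical} with $g(u)=L^{-1}W(u/L)e^{(1/2-s)u}$. The primes contribute $P(s)$, and $\widehat g(-\frac i2)=M(s)$. The higher prime powers contribute
\[
\ll\frac{z^{1/2-\sigma}}L\sum_{\nu\ge2}\sum_{p^\nu\le x^2}\frac{\log p}{p^{\nu/2}}\ll z^{1/2-\sigma},
\]
and the last integral in \eqref{classical} obeys the same bound. Finally, two integrations by parts give
\[
\widehat g(\gamma)=\int W(v)x^{v(1/2-\sigma)}e^{iL(\gamma-t)v}dv\ll\frac{z^{1/2-\sigma}(1+(\sigma-\frac12)L)^2}{1+L^2(t-\gamma)^2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{zeros}
Assume RH. There is a Dirichlet polynomial $S(s)=\sum_{p\le Y^{1/K}}c_p\,p^{-s}$ with $0\le c_p\le\log p/L$ such that
\[
Z(t)\ll1+\frac{\log|t|}L+|S(\tfrac12+it)|\qquad(|t|\ge z^{1/4}).
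\]
\end{lemma}

\begin{proof}
Let $\phi(v)=e^{-|v|}\max(1-|v|,0)$. On the real line $\widehat\phi$ is the convolution of a Poisson kernel and a Fej\'er kernel, so that $\widehat\phi(\xi)\gg(1+\xi^2)^{-1}$. For complex $\xi$, integration by parts gives $\widehat\phi(\xi)\ll e^{|\operatorname{Im}\xi|}(1+|\xi|)^{-2}$.

Put $\Delta=L/(20K)$ and apply \eqref{weil} with $g(u)=\Delta^{-1}\phi(u/\Delta)e^{-itu}$. Then $\widehat g(\xi)=\widehat\phi(\Delta(\xi-t))$, so the left-hand side is $\gg Z(t)-1$.

On the right-hand side, the first two terms are $\ll e^{\Delta/2}t^{-2}\ll1$, because $\Delta\le\delta L/40$. The integral is $\ll(\log|t|)/\Delta$, and the higher prime powers contribute $O(1)$. The primes contribute $-40K\operatorname{Re}S(\frac12+it)$, where $c_p=\phi(\log p/\Delta)\log p/L$.
\end{proof}

\section{Evaluation of the smoothed sum $\cS(y)$}

\subsection{Bounding the contribution of atypical integers}
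We prove Lemma \ref{approx}. In this subsection implied constants depend only on $\alpha$ and $A$, unless indicated. By Mertens' theorem,
\begin{equation}\label{harmonic}
\sum_{P^+(a)\le z}\frac{f^+(a)}a\ll L^\alpha,\qquad
\sum_a\frac{|b(a)|}a\le\sum_{P^+(a_0)\le1/\eta}\frac{f^+(a_0)}{a_0}\sum_{d_1,d_2\mid\cP}\frac{\beta^{\omega(d_1)+\omega(d_2)}}{d_1d_2}\ll L^\alpha.
\end{equation}
By \eqref{shiu}, inserting the weight $\psi$ in the sum of $f$ over $I_y$ costs $O(\delta HL^{\alpha-1})$. It therefore suffices to bound $\sum_{n\in I_y}|f(n)-\widetilde f(n)|$.

Write $n=am$ and $a=a_0a_1$, where the prime factors of $a_0$, $a_1$ and $m$ lie in $[2,1/\eta]$, $(1/\eta,z]$ and $(z,\infty)$ respectively. Then $\widetilde f(n)=b(a)r(m)$. Also $\Omega(m)\le K$, so $f(m)$ and $r(m)$ are $O_\delta(1)$.

Both $f(n)$ and $\widetilde f(n)$ are at most $x^{o(1)}$ in absolute value. By Lemma \ref{squares}, the $n$ for which $m$ is not squarefree are therefore negligible, and we discard them. For squarefree $m>1$ we have $r(m)=\prod_{p\mid m}\widetilde F(\log p/L)$. If $a_1$ is squarefree, then
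\[
b(a)=\theta(a)f(a),\qquad
\theta(a)=\frac{1_{a_0\le Y}}{2^{\omega(a_1)}}\#\{(d_1,d_2)\in\cD^2:\ d_1d_2=a_1\}\in[0,1],
\]
and consequently $|\widetilde f(n)|\le f^+(n)$. We distinguish three cases.

\smallskip
\emph{Case 1: $a>Y$.} We claim that the sum of $f^+(n)$ over these $n$ is $O(\delta HL^{\alpha-1})$. Only $O(zH/Y)$ integers in $I_y$ are divisible by a power $p^\nu>Y$ of a prime $p\le z$, and these are negligible. For the others we use $1\le20(\log a)/L$ and \eqref{shiu}, which give the bound
\[
\frac{20}L\sum_{\substack{p\le z\\ p^\nu\le Y}}f^+(p^\nu)\log p^\nu\sum_{p^\nu n'\in I_y}f^+(n')
\ll HL^{\alpha-2}\log z=\delta HL^{\alpha-1}.
\]
This disposes of $f(n)$ whenever $a>Y$, and of $\widetilde f(n)$ if in addition $a_1$ is squarefree.

All the remaining terms have $a\le Y^3$. For each such $a$, \eqref{sieve} shows that there are $O_\delta(H/(aL))$ values of $m$.

\smallskip
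\emph{Case 2: $a_1$ is not squarefree.} Now $p^2\mid a$ for some $p>1/\eta$. In the second sum in \eqref{harmonic} this means that $p\mid(d_1,d_2)$. The restriction gains a factor $O(\sum_{p>1/\eta}p^{-2})=O(\eta)$ in both sums in \eqref{harmonic}. These terms thus contribute $O_\delta(\eta HL^{\alpha-1})$.

\smallskip
\emph{Case 3: $a\le Y$ and $a_1$ is squarefree.} Here $m>1$ and
\begin{equation}\label{twoterms}
|f(n)-\widetilde f(n)|\le f^+(a)(1-\theta(a))|f(m)|+f^+(a)|f(m)-r(m)|.
\end{equation}
The sum $\sum f^+(a)(1-\theta(a))/a$ is at most the part of the second sum in \eqref{harmonic} in which $d_1$ or $d_2$ violates \eqref{typical}.

Give the divisors $d$ of $\cP$ probabilities proportional to $\beta^{\omega(d)}/d$. Then the primes occur independently, with probabilities $\beta/(p+\beta)$. Hence $\omega(d)$ has mean $\beta\log L+O_{\delta,\eta}(1)$ and variance $O(\log L)$. By Chebyshev's inequality, \eqref{typical} fails with probability $o(1)$. The first term in \eqref{twoterms} therefore contributes $o(HL^{\alpha-1})$.

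If $m$ has no prime factor in $(z,z^{1+\eta}]$, then $f(m)-r(m)\ll_\delta\eta+o(1)$ by (b). For given $a$, the number of other $m$ is, by \eqref{sieve},
\[
\ll\sum_{z<p\le z^{1+\eta}}\frac H{ap\log z}\ll_\delta(\eta+o(1))\frac H{aL}.
\]
By \eqref{harmonic}, the second term in \eqref{twoterms} contributes $O_\delta((\eta+o(1))HL^{\alpha-1})$. This proves Lemma \ref{approx}.

\subsection{The main term and its reduction to a contour integral}
We prove Lemma \ref{mainterm}. By Mellin inversion,
\[
\cS(y)=\frac1{2\pi i}\int_{(1)}B(s)R(s)\Phi(s)y^sds.
\]
Put $t_0=z^{1/4}$ and move the two half-lines $|t|\ge t_0$ to $\sigma=\frac12$. The integrand is entire, and the new half-lines give $\cE(y)$.

On the two horizontal segments, Lemma \ref{primes} and \eqref{Msmall} give $R(s)\ll z^{1/2-\sigma}L^{3K}$. By \eqref{harmonic} we have $B(s)\ll Y^{3(1-\sigma)}L^\alpha$, and by \eqref{Phi} we have $\Phi(s)y^s\ll Hx^{\sigma-1}$. Since $zY^3\le x$, these segments contribute $O(Hz^{-1/2}L^{3K+\alpha})$.

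On the segment $\sigma=1$, $|t|\le t_0$, we have $P(s)=M(s)+O(z^{-1/2}L^3)$. Moreover $M(1+it)\ll(1+|t|)^{-2}$ for all $t$. We may therefore replace $P$ by $M$ and extend the integral to the whole line, at a cost of $O(Hz^{-1/4}L^{3+\alpha})$.

Now
\[
\sum_{j=1}^K\frac{M(s)^j}{j!}=\int V(v)x^{v(1-s)}dv,\qquad V=\sum_{j=1}^K\frac{W^{*j}}{j!},
\]
where $*$ denotes additive convolution. The function $V$ is smooth, compactly supported and independent of $x$. We invert the Mellin transform and substitute $u=ax^v$. The extended integral becomes
\[
\frac1L\sum_a\frac{b(a)}a\int V\Big(\frac{\log(u/a)}L\Big)\psi\big(T(u/y-1)\big)du.
\]
Here $\log u=L+O(1)$. By \eqref{harmonic}, the expression equals $(y/T)\cM^*+O(HL^{\alpha-2})$, where
\[
\cM^*=\frac1L\int_0^1\psi(v)dv\,\sum_a\frac{b(a)}aV\Big(1-\frac{\log a}L\Big).
\]
This proves Lemma \ref{mainterm}.

\subsection{The integral on the critical line}
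We prove Lemma \ref{critical}. Let $s=\frac12+it$ with $t_0\le|t|\le U$, where $U\ge T$. We have $G(s)\ll1$, since $\eta$ is fixed. By Lemma \ref{primes} and \eqref{Msmall} we have $R(s)\ll Z(t)^K$. Set
\[
\Xi=L^{\beta\log\beta}\exp\big(|\log\beta|(\log L)^{2/3}\big),\qquad D_0=\Xi^{-1/2}D,\qquad D_1=\Xi^{-1/2}DS^K.
\]
Since $|S|^K\le1+|S|^{2K}$, Lemma \ref{zeros} yields
\begin{equation}\label{pointwise}
B(s)R(s)\ll\Xi\Big(\frac{\log U}L\Big)^K\big(|D_0(s)|^2+|D_1(s)|^2\big).
\end{equation}

Write $D_i(s)=\sum_{n\le Y^2}c_i(n)n^{-s}$. For $d\in\cD$, condition \eqref{typical} gives $\beta^{\omega(d)}\le\Xi$, whence $|c_0(d)|\le\beta^{\omega(d)/2}$. If $n=dp_1\cdots p_K$, then $\omega(n)$ and $\Omega(n)$ are both within $K$ of $\omega(d)$. Also $\sum_{p\mid n}c_p\le1$. Consequently
\begin{equation}\label{coefficients}
c_i(n)\ll\beta^{\omega(n)/2}\quad\text{and}\quad c_i(n)\ll\beta^{\Omega(n)/2}\qquad(i=0,1).
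\end{equation}
By \eqref{mvt},
\[
\int_{-U}^U|D_i(\tfrac12+it)|^2dt\ll U\sum_{n\le x}\frac{\beta^{\omega(n)}}n\ll UL^\beta.
\]
We use this for $U=2^\ell T$ with $\ell\ge0$. Together with \eqref{Phi} and \eqref{pointwise} it gives
\[
\cE(y)\ll\sqrt x\,\Xi L^\beta\sum_{\ell\ge0}\frac{(\ell+1)^K}{2^\ell}\ll\sqrt x\,\Xi L^\beta=h_\alpha L^{\alpha-1},
\]
which is the first assertion.

Now let $\alpha=1$, so that $\beta=\frac12$. We majorize the indicator of $[x,2x]$ by a smooth function of $y/x$ and integrate twice by parts. This gives
\begin{equation}\label{double}
\int_x^{2x}|\cE(y)|^2dy\ll x^2\iint_{|t|,|t'|\ge t_0}\frac{|(BR\Phi)(\frac12+it)(BR\Phi)(\frac12+it')|}{1+(t-t')^2}dt\,dt'.
\end{equation}
In view of \eqref{pointwise}, we need to bound
\[
J_{ij}(U)=\int_\R\int_{-U}^U|D_i(\tfrac12+it)D_j(\tfrac12+it+iv)|^2dt\,\frac{dv}{1+v^2}\qquad(i,j\in\{0,1\}).
\]
The product has length $Y^4\le U$, so we may apply \eqref{mvt} in $t$. We then use $\int_\R e^{iv\xi}(1+v^2)^{-1}dv=\pi e^{-|\xi|}$ and \eqref{coefficients} to obtain
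\[
J_{ij}(U)\ll U\sum_{n_1n_2=n_3n_4\le x}\frac{2^{-\Omega(n_1n_2)}}{n_1n_2}\min\Big(\frac{n_2}{n_4},\frac{n_4}{n_2}\Big).
\]
Every solution has the form $n_2=ga$, $n_4=gc$, $n_1=ec$, $n_3=ea$, and by symmetry we may take $a\le c$. From the bound $\sum_{a\le c}2^{-\Omega(a)}\ll c/\sqrt{\log2c}$ and partial summation, we get
\[
J_{ij}(U)\ll U\bigg(\sum_{g\le x}\frac{2^{-\Omega(g)}}g\bigg)^2\sum_{c\le x}\frac{2^{-\Omega(c)}}{c^2}\sum_{a\le c}2^{-\Omega(a)}
\ll UL\sum_{c\le x}\frac{2^{-\Omega(c)}}{c\sqrt{\log2c}}\ll UL\log L.
\]
Splitting \eqref{double} dyadically according to $\max(|t|,|t'|)$, we conclude that
\[
\int_x^{2x}|\cE(y)|^2dy\ll\frac{x^2}T\,\Xi^2L\log L\sum_{\ell\ge0}\frac{(\ell+1)^{2K}}{2^\ell}\ll xHL^{1-\log2+o(1)}.
\]
This proves Lemma \ref{critical}, and with it Theorems \ref{general} and \ref{exceptional}.

\section{Large prime factors and situation of shorter intervals}

\subsection{The intervals $(x,x+C\sqrt x]$}
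For Theorem \ref{thmprime} we are free to weight the integers, and we use a divisor weight, for which $Q(1)=0$. Fix $\vartheta$ with $1/(C+2)<\vartheta<1/2$. We now set
\[
D(s)=\sum_{d\le x^\vartheta}d^{-s},\qquad \Delta=\tfrac12\log(1+Cx^{-1/2}),\qquad \phi(u)=\max(1-|u|/\Delta,0).
\]
Then $0\le\widehat\phi(\xi)\ll\Delta(1+\Delta|\xi|)^{-2}$ for real $\xi$, and $\widehat\phi(\pm\frac i2)=\Delta+O(\Delta^2)$. Put
\[
g(u)=\sum_{d_1,d_2\le x^\vartheta}\frac{\phi(u+\log d_1d_2-L-\Delta)}{\sqrt{d_1d_2}},\qquad
\Sigma=\sum_n\frac{\Lambda(n)}{\sqrt n}g(\log n).
\]
Every non-zero term of $\Sigma$ has $x<nd_1d_2<x+C\sqrt x$, and hence $n>x^{1-2\vartheta}$.

Suppose that $n$ is a proper prime power. Then $nd_1d_2$ is divisible by a square $e^2$ with $e\ge n^{1/3}$. Each integer of the interval contributes at most $x^{-1/2+o(1)}$ to $\Sigma$, so by Lemma \ref{squares} such terms contribute $o(1)$. It is therefore enough to show that $\Sigma\to\infty$.

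We have $\widehat g(\xi)=\widehat\phi(\xi)e^{i\xi(L+\Delta)}D(\frac12+i\xi)^2$ and $D(1)=\vartheta L+O(1)$. The last integral in \eqref{classical} is $\ll\widehat g(\frac i2)\ll1$. Hence RH gives
\begin{equation}\label{sigma}
\Sigma\ge\frac C2\vartheta^2L^2-\sum_\gamma\widehat\phi(\gamma)|D(\tfrac12+i\gamma)|^2+O(L).
\end{equation}

The sum over zeros is $\sum_\gamma\widehat g_1(\gamma)$ for the even, non-negative function
\[
g_1(u)=\sum_{d_1,d_2\le x^\vartheta}\frac{\phi(u+\log(d_1/d_2))}{\sqrt{d_1d_2}}.
\]
We bound it by \eqref{weil}. The first two terms are $\ll\Delta D(0)D(1)\ll1$. Keeping only the terms with $nd_1=d_2$, we have
\[
2\sum_n\frac{\Lambda(n)}{\sqrt n}g_1(\log n)\ge2\sum_{d\le x^\vartheta}\frac{\log d}d=\vartheta^2L^2+O(1).
\]

For the integral we use $\widehat g_1\ge0$ and $\Theta(\xi)\le\frac12L+\log(2+\Delta|\xi|)+O(1)$. Since $|\log(d_1/d_2)|>\Delta$ for $d_1\ne d_2$, we have
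\[
\frac1{2\pi}\int_\R\widehat g_1(\xi)d\xi=g_1(0)=\vartheta L+O(1).
\]
Moreover $\int_\R\widehat g_1(\xi)\log(2+\Delta|\xi|)d\xi\ll L$, by \eqref{mvt} in dyadic ranges. Altogether
\[
\sum_\gamma\widehat g_1(\gamma)\le\tfrac12\vartheta L^2-\vartheta^2L^2+O(L).
\]

Inserting this in \eqref{sigma} yields
\[
\Sigma\ge\frac\vartheta2\big((C+2)\vartheta-1\big)L^2+O(L),
\]
which tends to infinity. Thus the interval contains a multiple of a prime greater than $x^{1-2\vartheta}$. Taking $\vartheta$ close to $1/(C+2)$ proves Theorem \ref{thmprime}.

\subsection{The limit of the method}
One expects \eqref{mobius} and \eqref{dickman} to hold for $h=x^\eps$, so the exponent $\kappa_0$ does not reflect the truth. Our polynomial $B$ is nevertheless best possible in the following sense. Helson's inequality \cite{helson} states that
\[
\sum_a\frac{|b(a)|^2}{a\,d_2(a)}\le\bigg(\lim_{U\to\infty}\frac1{2U}\int_{-U}^U|B(\tfrac12+it)|dt\bigg)^2
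\]
for every Dirichlet polynomial $B(s)=\sum b(a)a^{-s}$.

An approximation to $\mu$ as in Lemma \ref{approx} has $|b(a)|\ge\frac12$ on a set of $a\le x$ whose reciprocal sum is $\gg L$. Outside a set with reciprocal sum $o(L)$ we have $d_2(a)\le L^{\log2+o(1)}$. The limiting mean of $|B|$ is therefore at least $L^{\kappa_0-o(1)}$. This suggests that a smaller exponent in Theorem \ref{thmall} would require cancellation from the factor $y^{it}$ in $\cE(y)$, which we have not used.

Likewise, the exponent in Theorem \ref{thmprime} exceeds $3/4$ only when $C>6$. The theorem gives nothing new for $C=1$.

\end{document}
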